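\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
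\numberwithin{equation}{section}

\title{Quantum Diffusion up to Stretched Exponential Times\\ for Band Matrices with General Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a real symmetric or complex Hermitian random band matrix of band width $W$ on a $d$-dimensional torus of side $N$. The band has a general shape, and the entries are independent and centred, with subexponential tails. We show that the evolution $\ee^{-\ii tH/2}$ is diffusive up to times $\exp(W^c)$ if $d\ge2$, and up to times $W^2/(\log W)^C$ if $d=1$. Erd\H os and Knowles proved this for $t\ll W^{d/3}$. The convergence holds at fixed times and in mean square, with no upper bound on $N$. It holds from every initial site if the ensemble is translation invariant, and from most sites otherwise. For $d\ge2$ we also show that all bulk eigenvectors are completely delocalized once $W\ge(\log N)^C$. Both results follow from a local law for doubly stochastic variance profiles whose control parameter is the Green function of the associated random walk.
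\end{abstract}

\section{Introduction}

Erd\H os and Knowles \cite{EK1,EK2} showed that a quantum particle whose Hamiltonian is a $d$-dimensional random band matrix $H$ of band width $W$ moves diffusively up to times $W^{d\kappa}$, $\kappa<1/3$. Its expected position distribution converges, after rescaling, to an explicit mixture of Gaussians. The paper \cite{EK2} allows a general band shape and any symmetric law with subexponential tails.

The goal of this paper is to remove the restriction $\kappa<1/3$. We reach every $\kappa<2$ if $d=1$. If $d\ge2$ we reach every $\kappa<\infty$, and in fact times $\exp(W^c)$. The law of the entries need not be symmetric, and we prove convergence of the random position distribution itself.

Most work after \cite{EK2} describes diffusion through the resolvent $G=(H-E-\ii\eta)^{-1}$, which corresponds to an average over times of order $1/\eta$. The profile of $|G_{xy}|^2$ was identified in \cite{EKYY1}; see also \cite{HM}. For $d=1$, Yau and Yin \cite{YY} proved diffusion in this sense, and delocalization, for Gaussian block matrices with $W\ge N^{1/2+\eps}$. Erd\H os and Riabov \cite{ER} extended this to general laws and profiles. For $d\ge2$ and complex Gaussian entries, the range $W\ge N^\eps$, which corresponds to times polynomial in $W$, is covered by \cite{YYY,DYYY2,FYY1,DYYY3}. For the Gaussian block model in $d=2$, Lai and Yang \cite{LY} proved delocalization for $W\ge(\log N)^{1+\eps}$ and the diffusion profile for $W\ge(\log N)^{2+\eps}$; they leave $d\ge3$ to future work. For general laws in $d\ge2$, the best result we know of is that of Yang and Yin \cite{YY3}. It gives an averaged form of delocalization for $N\le W^{1+d/2}$, which corresponds to times up to $W^d$. It is remarked in \cite{FYY1} that non-Gaussian entries seem to require new ideas already for $d=2$.

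Our results therefore go beyond these works in two main respects. For $d\ge2$ they pass the time $W^d$ for general laws. For $d\ge3$ they pass all polynomial times, which appears to be new even for Gaussian entries. For $d=1$ the gain over \cite{ER} is modest. Our powers of logarithms are much larger than those of \cite{LY}, and we do not address pointwise profiles, quantum unique ergodicity or eigenvalue statistics.

The proof has two ingredients. The first is a matrix martingale, driven by resampling of single entries, whose law at time $s$ is exactly that of $\sqrt sH$. It replaces the matrix Brownian motion, so no comparison with a Gaussian ensemble is needed. The second is an estimate of the matrix $(|G_{xy}|^2)$ as a \emph{Dirichlet form}. We show that each error term along the flow is small relative to the form itself. This requires no information on the spatial decay of $G$, and the dimension plays no role.

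Several ideas come from earlier work. We move the spectral parameter along a characteristic, as in \cite{SW,DY,YY}. Henheik and Knowles \cite{HK} combined a characteristic with a jump process for Erd\H os--R\'enyi graphs, and martingales with marginals $\sqrt sX$ are classical \cite{MY}. Flow estimates that close at the level of two resolvents appear in \cite{FYY2,LY}, and \cite{LY} also estimates the two-resolvent error in operator norm. The cancellation behind our form bound is related to the sum-zero property of \cite{YYY,YY} and to the regularizations of \cite{ER}. Appendix \ref{app:regular} follows \cite{EKYY1,EKYY2}, except for one estimate, which is the sparsification argument of \cite{SS}.

The paper is organized as follows. Sections \ref{sec:setup} and \ref{sec:results} contain the model and the results. In Section \ref{sec:trunc} we truncate the lattice and the entries. Section \ref{sec:flow} introduces the flow. We estimate the Dirichlet form in Section \ref{sec:form} and the resolvent entries in Section \ref{sec:entries}, which completes the proof of the local law. In Section \ref{sec:time} we deduce diffusion and delocalization. Two auxiliary results are proved in the appendices.

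\subsubsection*{Conventions}
Positive constants $C,c$ may vary between occurrences and depend only on fixed parameters. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ for norms of vectors, $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm, and $\|P\|_{\max}:=\max|P_{xy}|$. For a matrix, $\re P:=(P+P^*)/2$ and $\im P:=(P-P^*)/2\ii$. The standard basis is $(\delta_x)$. In commutators, in traces, and in products with $G$ or $U$, the vectors $g,h,k,\phi$ stand for diagonal matrices.

\section{The setup}\label{sec:setup}

Let $\Lambda$ be a set of $n$ points and $S=(S_{xy})_{x,y\in\Lambda}$ a symmetric matrix with nonnegative entries and row sums one. Let $A$ be a Hermitian random matrix whose entries, real or complex, are independent up to symmetry. We assume that for some fixed $0<\alpha\le1$ and $\beta>0$
\begin{equation}\label{tails}
\E A_{xy}=0,\qquad \E|A_{xy}|^2=1,\qquad \P(|A_{xy}|>r)\le\beta\ee^{-r^\alpha}\quad(r\ge0).
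\end{equation}
The laws may otherwise depend on $x,y$ and on all parameters. We set $H_{xy}:=\sqrt{S_{xy}}A_{xy}$.

Band matrices are the following special case. Let $\Lambda=\Lambda_N:=\Z^d\cap[-N/2,N/2)^d$, viewed as a torus, and let $[x]_N\in\Lambda_N$ be the representative of $x\in\Z^d$. Fix an even probability density $f$ on $\R^d$ that is continuous almost everywhere and satisfies
\begin{equation}\label{fdecay}
\int\dd x\,(1+|x|^2)\sup_{|y-x|\le1}f(y)<\infty .
\end{equation}
Let $\Sigma$ be its covariance matrix. The variances are
\begin{equation}\label{band}
S_{xy}:=\frac{f([x-y]_N/W)+f([y-x]_N/W)}{2M},\qquad M:=\sum_{x\in\Lambda_N}f(x/W).
\end{equation}
The two terms in the numerator agree unless a coordinate of $[x-y]_N$ is $-N/2$. This class contains that of \cite{EK2}. We call a band matrix \emph{homogeneous} if the law of $A_{xy}$ depends only on $[x-y]_N$.

\section{Results}\label{sec:results}

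For a band matrix, the displacement at time $t$ of a particle started at $y$ has the random distribution
\[
\varrho_y(t,x):=\bigl|\ip{\delta_{y+x}}{\ee^{-\ii tH/2}\delta_y}\bigr|^2,\qquad x\in\Lambda_N .
\]
Let $\mathcal G_T$ be the centred Gaussian measure with covariance $T\Sigma$. The limit found in \cite{EK1,EK2} is the probability measure
\[
L_T:=\int_0^1\dd\mu\;\frac4\pi\frac{\mu^2}{\sqrt{1-\mu^2}}\;\mathcal G_{\mu T}.
\]

\begin{theorem}\label{thm:main}
Let $H$ be a band matrix. Let $\tau=\tau(W)\to\infty$ satisfy
\begin{equation}\label{times}
\tau\le W^2(\log W)^{-321/\alpha}\quad\text{if }d=1,\qquad
\tau\le\exp(W^{\alpha/81})\quad\text{if }d\ge2 .
\end{equation}
Set $\ell:=W\sqrt\tau$, and let $N=N(W)$ be any sequence with $N/\ell\to\infty$. Then for all $T_0>0$ and $\varphi\in C_b(\R^d)$
\begin{equation}\label{main}
\lim_{W\to\infty}\;\sup_{0\le T\le T_0}\;\frac1{N^d}\sum_{y}\E\,\Bigl|\sum_x\varrho_y(\tau T,x)\,\varphi(x/\ell)-\int\varphi\,\dd L_T\Bigr|^2=0 .
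\end{equation}
If $H$ is homogeneous, the expectation does not depend on $y$, and \eqref{main} holds for $y=0$ without the average.
\end{theorem}

\begin{remark}
For homogeneous matrices, Theorem 3.1 of \cite{EK2} follows by taking $\tau=W^{d\kappa}$ with $\kappa<1/3$ and $N\ge W^{1+d/6}$. For inhomogeneous laws, \cite{EK2} treats a prescribed initial site, whereas \eqref{main} covers all but a vanishing fraction of the sites. We do not prove convergence from a prescribed site in that case. The two results below do not involve homogeneity.
\end{remark}

\begin{remark}
The condition $N/\ell\to\infty$ is needed because $L_T$ has unbounded support. For $d=1$, the time $W^2$ corresponds to the distance $W^2$. This is the scale on which localization is proved in \cite{Dr} for a class of band matrices, so the exponent $2$ in \eqref{times} should be optimal.
\end{remark}

The second theorem concerns a general profile $S$. For $z=E+\ii\eta$ with $\eta>0$, let $m=m(z)$ be the solution of $m+1/m=-z$ with $\im m>0$, and set
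\begin{equation}\label{Psi}
G(z):=(H-z)^{-1},\qquad F_{xy}(z):=|G_{xy}(z)|^2,\qquad
\Psi^2:=\max_{x,y}\sum_{k\ge1}(1+\eta)^{1-k}(S^k)_{xy}.
\end{equation}
Thus $\Psi^2$ measures how often the random walk generated by $S$ visits a given site in its first $1/\eta$ steps.

\begin{theorem}\label{thm:local}
For each $\gamma\in(0,1)$ there is a constant $C_0=C_0(\alpha,\beta,\gamma)$ with the following property. Suppose that the spectrum of $S$ lies in $[-1+\gamma,1]$, that $|E|\le2-\gamma$ and $0<\eta\le1$, and that $K$ satisfies
\begin{equation}\label{Kcond}
K^\alpha\ge C_0\log(2n/\eta),\qquad \Psi\le K^{-40}.
\end{equation}
Then with probability at least $1-\ee^{-K^\alpha/4}$
\begin{equation}\label{local}
\|G(z)-m\|_{\max}\le K^8\Psi,\qquad
\Bigl\|F(z)-\frac{|m|^2}{1-|m|^2S}\Bigr\|\le\frac{K^{11}\Psi}{\eta}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:deloc}
Let $H$ be a band matrix, and fix $\gamma\in(0,1)$ and $k>0$. There is a constant $C$ such that the following holds with probability at least $1-N^{-k}$ whenever $(\log N)^C\le W\le N/C$ and $N\ge C$. Every normalized eigenvector $\psi$ with eigenvalue in $[-2+\gamma,2-\gamma]$ satisfies
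\[
\|\psi\|_\infty^2\le(\log N)^C\bigl(N^{-d}+\mathbf 1(d=1)W^{-2}\bigr).
\]
\end{corollary}

\section{Truncations}\label{sec:trunc}

\subsection{Truncation of the lattice}

The $\varrho_y(t,\cdot)$ are probability measures and the family $(L_T)_{T\le T_0}$ is tight. It therefore suffices to prove \eqref{main} for $\varphi\in C_c^\infty(\R^d)$. Set $N_0:=\lceil W\tau^3\rceil$.

\begin{lemma}\label{lem:N}
It suffices to prove Theorem \ref{thm:main} for $N\le N_0^2$.
\end{lemma}

\begin{proof}
Let $N>N_0^2$. Choose disjoint cubes of side $N_0$ that cover all but a fraction $d/N_0$ of $\Lambda_N$. Let $S'$ equal the profile \eqref{band} of the torus $\Lambda_{N_0}$ on each cube, and zero elsewhere. Set $H'_{xy}:=\sqrt{S'_{xy}}A_{xy}$.

Let $q$ be the probability measure on $\Z^d$ proportional to $f(\cdot/W)$. If $x$ has $\ell^\infty$-distance $r$ from the boundary of its cube, then $S_{xy}$ and $S'_{xy}$ are both at least $q(y-x)$ for $\|y-x\|_\infty\le r$. Hence $\sum_y|S_{xy}-S'_{xy}|\le2\sum_{\|v\|_\infty>r}q(v)$. The first moment of $q$ is $O(W)$, so
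\[
N^{-d}\,\E\|H-H'\|_\HS^2\le N^{-d}\sum_{x,y}|S_{xy}-S'_{xy}|\le CW/N_0\le C\tau^{-3}.
\]
By Duhamel's formula, $\|\ee^{-\ii tH/2}-\ee^{-\ii tH'/2}\|_\HS\le t\|H-H'\|_\HS$. We may therefore replace $H$ by $H'$ in \eqref{main}. Since $\varphi$ has compact support, for all but a fraction $O(\ell/N_0)$ of the sites $y$ the resulting term equals the corresponding term on the torus $\Lambda_{N_0}$. It remains to apply the theorem, for each $W$, to the cube with the largest contribution.
\end{proof}

\subsection{Truncation of the entries}

\begin{lemma}\label{lem:A}
To prove Theorem \ref{thm:local}, it suffices to prove \eqref{local} with probability at least $1-\ee^{-K}$ when $|A_{xy}|\le K$ for all $x,y$.
\end{lemma}

\begin{proof}
Consider an entry $a$ with $q:=\E|a|^2\mathbf 1(|a|>K)>0$. By \eqref{tails}, $q\le C\ee^{-K^\alpha/2}$. Let $\Omega$ be the union of $\{|a|>K\}$ and an independent event of probability $q$. Then $q\le\P(\Omega)\le2q$ and $\E[|a|^2\mid\Omega]\le2$. Let $a_0$ and $a_1^2$ be the mean and variance of $a$ given $\Omega$. On $\Omega$ replace $a$ by $a_0\pm a_1$, with an independent fair sign. The new variable is centred, has variance one, is bounded by $K$, and is real if $a$ is. The whole matrix changes with probability at most $Cn^2\ee^{-K^\alpha/2}$, and the claim follows from \eqref{Kcond}.
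\end{proof}

In Sections \ref{sec:flow}--\ref{sec:entries} we assume $|A_{xy}|\le K$ and the hypotheses of Theorem \ref{thm:local}; the tail bound in \eqref{tails} is no longer used. Constants depend only on $\gamma$. We choose $C_0$ last, so that $K\ge C_0\log(2n/\eta)$ exceeds any such constant.

\section{The resampling flow}\label{sec:flow}

\subsection{Definition of the flow}

Set $\omega:=m/|m|$, $s_0:=\ee^{-K}$ and $s_1:=|m|^2$. For $s\in[s_0,s_1]$ define
\[
z_s:=-\omega^{-1}-s\omega,\qquad \lambda:=1-s,\qquad \eta_s:=\im z_s=\lambda\im\omega,\qquad \Theta_s:=(1-sS)^{-1}.
\]
The equation for $m$ gives $z_{s_1}=\sqrt{s_1}\,z$ and $|m|^{-2}=1+\eta/\im m$. Since $c\le\im m\le|m|<1$, we have $c\lambda\le\eta_s\le\lambda$ and $c\le s_1\le(1+\eta)^{-1}$. Consequently
\begin{equation}\label{basic}
S_{xy}\le(S\Theta_s)_{xy}\le\Psi^2,\qquad \Psi^2\ge\frac1n,\qquad \int_{s_0}^{s_1}\frac{\dd s}{\lambda}\le K.
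\end{equation}

An \emph{edge} is a set $e=\{a,b\}\subset\Lambda$, where $a=b$ is allowed. Let $\mathsf H(s_0)$ have the law of $H$. Attach to each edge an independent Poisson clock of rate $1/(2s)$. When it rings, replace $\mathsf H_{ab}=\overline{\mathsf H_{ba}}$ by an independent sample of $H_{ab}$. Then $\mathsf H(s)$ has the law of $H$ for all $s$. We set
\[
H_s:=\sqrt s\,\mathsf H(s),\qquad G_s:=(H_s-z_s)^{-1}.
\]
Thus $\sqrt{s_1}\,G_{s_1}$ has the law of $G(z)$. We usually omit the index $s$.

A jump of $H_s$ at $e=\{a,b\}$ is a Hermitian matrix $\Delta$ whose only nonzero entries are $\Delta_{ab}$ and $\Delta_{ba}$. We write $|\Delta|:=|\Delta_{ab}|\le2K\Psi$. A prime denotes the value of a quantity after the jump. Let $\nu[\,\cdot\,]$ be integration against the jump intensity: the sum over all edges of the expectation over the new sample, divided by $2s$. Then
\[
\nu[\Delta]=-\frac{H_s}{2s},\qquad \nu\bigl[|\Delta_{ab}|^2\bigr]=\wt S_{ab}:=\frac{S_{ab}+|\mathsf H_{ab}|^2}{2}.
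\]
Between jumps, $\partial_sH_s=H_s/(2s)=-\nu[\Delta]$. For a smooth function $\Phi_s=\Phi(s,H_s)$ we therefore have
\begin{equation}\label{dynkin}
\Phi_s=\Phi_{s_0}+\int_{s_0}^s\cA\Phi+\cM_s,\qquad
\cA\Phi:=\partial_s\Phi+\nu[\Phi'-\Phi-\partial_\Delta\Phi].
\end{equation}
Here $\partial_\Delta$ is the derivative with respect to the matrix in the direction $\Delta$, and the martingale $\cM$ is the compensated sum of the jumps $\Phi'-\Phi$.

\subsection{The stopping time}

Let $F_{xy}:=|G_{xy}|^2$. By the Ward identity $GG^*=G^*G=\im G/\eta_s$, row $x$ and column $x$ of $F$ both sum to $\pi_x:=\im G_{xx}/\eta_s$. The main object of the proof is the Laplacian
\[
B:=\diag(\pi)-F ,
\]
which need not be symmetric. We compare it with $\bar B:=\lambda^{-1}-\Theta_s=s\lambda^{-1}(1-S)\Theta_s$. Define
\[
J:=\Theta_{s_1}^{1/2},\qquad w:=\bigl(\lambda^{-1}(1-s_1S)\Theta_s\bigr)^{1/2},\qquad \|h\|_w:=\|wh\|,\qquad Z:=w^{-1}(B-\bar B)w^{-1}.
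\]
With $D:=1-S$, the spectral theorem gives
\begin{equation}\label{wbounds}
0\le\bar B\le w^2\le2/\lambda,\qquad D\le2J^{-2}\le4\lambda w^2 .
\end{equation}
Moreover $w^{-2}=\lambda+\lambda(s_1-s)S\Theta_{s_1}$, so \eqref{basic} yields
\begin{equation}\label{dual}
\|w^{-1}u\|^2\le\lambda\|u\|^2+\lambda^2\Psi^2\|u\|_1^2 .
\end{equation}

Our small parameter is $\eps:=K^8\Psi$. By \eqref{Kcond},
\begin{equation}\label{eps}
\eps\le K^{-32},\qquad K^3\eps^3\le\eps^{5/2}\le\Psi^2,\qquad \eps^2\le\Psi .
\end{equation}
Let $\wt D$ be the Laplacian of $\wt S$, that is, $(\wt Dh)_a:=\sum_b\wt S_{ab}(h_a-h_b)$.

\begin{definition}\label{def:regular}
A value $\mathsf H$ of the random matrix is \emph{regular} if the following hold.
\begin{itemize}
\item[(i)] $\max_a|\sum_b\wt S_{ab}-1|\le K^2\Psi$ and $\|J(\wt D-D)J\|\le K^2\Psi$.
\item[(ii)] For every $s\in[s_0,s_1]$ such that $G=(\sqrt s\,\mathsf H-z_s)^{-1}$ satisfies $\|G-\omega\|_{\max}\le2\eps$, we have
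\[
\|G-\omega\|_{\max}\le C_1K^4\bigl(\Psi+\|SFS\|_{\max}^{1/2}\bigr).
\]
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:regular}
For a suitable $C_1=C_1(\gamma)$, the matrix $H$ is regular with probability at least $1-\ee^{-2K}$.
\end{proposition}

\begin{proof}
See Appendix \ref{app:regular}.
\end{proof}

Given the clocks, each state visited by $\mathsf H(s)$ has the law of $H$. The expected number of rings is at most $n^2K$. Hence
\begin{equation}\label{allregular}
\P\bigl(\mathsf H(s)\text{ is regular for all }s\bigr)\ge1-(1+n^2K)\ee^{-2K}.
\end{equation}
Let $\sigma$ be the infimum of the times at which one of the conditions
\begin{equation}\label{stop}
\mathsf H(s)\text{ is regular},\qquad \|G-\omega\|_{\max}\le\eps,\qquad \|Z\|\le K^3\eps
\end{equation}
fails, with $\sigma:=s_1$ if there is no such time. Initially $\|H_{s_0}\|\le K\sqrt n\,\ee^{-K/2}$ and $\|w^{-1}\|^2\le C/\eta$. For large $C_0$ this gives
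\begin{equation}\label{initial}
\|G-\omega\|+\|F-1\|+\|Z\|\le\ee^{-K/3}\le\Psi^2\qquad\text{at }s=s_0 .
\end{equation}

\subsection{A priori bounds}

Let $s<\sigma$. From \eqref{stop} we get
\begin{equation}\label{apriori}
|G_{xy}|\le\delta_{xy}+\eps,\qquad \|G\delta_x\|^2=\|G^*\delta_x\|^2=\pi_x=\frac{1+O(\eps)}\lambda,\qquad \|G\|\le\frac C\lambda .
\end{equation}
Since $F-\Theta_s=\diag(\pi)-\lambda^{-1}-wZw$, we also have
\begin{equation}\label{FTheta}
\|F-\Theta_s\|\le C(\eps+\|Z\|)/\lambda .
\end{equation}
If $\phi\ge0$ satisfies $\|\phi\|_1\le2$ and $\|\phi\|_\infty\le\eps$, the Ward identity gives
\begin{equation}\label{block}
\|G\phi G^*\|=\|G^*\phi G\|=\eta_s^{-1}\|\phi^{1/2}(\im G)\phi^{1/2}\|\le\eta_s^{-1}\bigl(\|\phi\|_\infty+\eps\|\phi\|_1\bigr)\le C\eps/\lambda .
\end{equation}
The matrix $\wt S$ satisfies $\wt S_{ab}\le K^2S_{ab}\le\eps^2$. By regularity its row sums are $1+O(\eps)$, and $\|\wt S-S\|\le C\eps$.

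The restriction of $G$ to $e\times e$ has norm at most $2$. For a jump at $e$ we therefore have
\begin{equation}\label{Gamma}
G'=G-G\Gamma G,\qquad \Gamma:=\sum_{j\ge0}(-\Delta G)^j\Delta=\Delta-\Delta G\Delta+O(|\Delta|^3),
\end{equation}
and $\Gamma$ is supported on $e\times e$. If $a\ne b$, the diagonal entries of $\Gamma$ are $O(|\Delta|^2)$. Hence
\begin{equation}\label{Shat}
\wh S_{ij}:=\nu\bigl[|\Gamma_{ij}|^2\bigr]\le C\wt S_{ij}+C\eps^2\delta_{ij}.
\end{equation}
In particular, $\wh S$ has entries $O(\eps^2)$ and bounded row and column sums.

Replacing $H$ by its transpose transposes $G$, $F$, $B$ and $Z$, and preserves all assumptions as well as $\sigma$. Every estimate below thus has a transposed version.

\subsection{A martingale bound}

We use the matrix Freedman inequality \cite{Tr}. Let a discrete martingale of $k\times k$ matrices start at $0$ and have increments $X_j$ with $\|X_j\|\le R$. Suppose that $\|\sum_j\E_{j-1}X_j^*X_j\|$ and $\|\sum_j\E_{j-1}X_jX_j^*\|$ are at most $v$. Then its norm ever reaches $r$ with probability at most
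\begin{equation}\label{freedman}
2k\exp\Bigl(-\frac{r^2/2}{v+Rr/3}\Bigr).
\end{equation}

\begin{lemma}\label{lem:mart}
Let $\Phi$ in \eqref{dynkin} take values in the $k\times k$ matrices. Suppose that for $s<\sigma$ the possible jumps $X=\Phi'-\Phi$ satisfy, with a deterministic $R$,
\[
\|X\|\le R,\qquad \|\nu[X^*X]\|\le R^2/\lambda,\qquad \|\nu[XX^*]\|\le R^2/\lambda .
\]
Then $\sup_{s\le\sigma}\|\cM_s\|\le4KR$ with probability at least $1-2k\ee^{-2K}$.
\end{lemma}

\begin{proof}
Divide $[s_0,s_1]$ into short intervals. In each of them take the increment of $\cM_{s\wedge\sigma}$ up to and including the first ring of a clock. The total jump rate is bounded, so these martingale increments have norm at most $2R$ if the mesh is small. By \eqref{basic} we may apply \eqref{freedman} with $v=KR^2$ and $r=4KR$. As the mesh tends to zero, the discrete martingale differs from $\cM_{s\wedge\sigma}$ at the grid points by $o(1)$, uniformly and almost surely. The claim follows by right-continuity.
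\end{proof}

\section{The Dirichlet form}\label{sec:form}

In this section we improve the last bound of \eqref{stop}.

\begin{proposition}\label{prop:Z}
With probability at least $1-2n\ee^{-2K}$ we have $\sup_{s\le\sigma}\|Z_s\|\le CK^2\eps$.
\end{proposition}

\subsection{Sketch of the argument}

To leading order $F$ solves $\partial_sF=FSF$, as does $\Theta_s$. This equation strongly amplifies errors on slowly varying vectors. It does not amplify them when they are measured relative to $w^2$. We must therefore bound each error in $\ip g{Bh}$ by a product of two commutators, $\|[G,g]\|_\HS\|[G,h]\|_\HS$.

These commutators appear when $B$ is written in terms of the Cayley transform $U:=1+2\ii\eta_sG$. This matrix is unitary and satisfies $UG^*=G^*U=G$. For real vectors $g,h$ we have
\begin{equation}\label{BU}
\ip g{Bh}=\frac1{4\eta_s^2}\tr\bigl(gh-g\wt h\bigr),\qquad \wt h:=UhU^* ,
\end{equation}
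because $|U_{xy}|^2=\delta_{xy}-4\eta_s^2B_{xy}$. A jump multiplies $U$ by a unitary close to the identity, and the Taylor expansion of \eqref{BU} then consists of products of commutators. For the martingale term one commutator is enough, thanks to \eqref{dual}.

Throughout this section $s<\sigma$, and $g,h$ are real with $\|g\|_w=\|h\|_w=1$. We write $\approx$ for equality up to $O(\eps/\lambda)$.

\subsection{Bounds on commutators}

We have $\|[G,h]\|_\HS^2=\sum F_{xy}(h_x-h_y)^2=2\ip h{Bh}$, and the same holds for $G^*$. Therefore \eqref{wbounds}, \eqref{stop} and the Cauchy--Schwarz inequality give
\begin{equation}\label{energy}
\|[G,h]\|_\HS\le2,\qquad \|Bh\|+\|B^*h\|\le C\lambda^{-1/2},\qquad \ip h{\wt Dh}\le C\|J^{-1}h\|^2\le C\lambda .
\end{equation}
Let $h^a:=h-h_a$ be the vector $h$ shifted by a constant, and set
\[
\cN_e(h):=\max_{a,i\in e}\bigl(\|h^aG\delta_i\|+\|h^aG^*\delta_i\|\bigr).
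\]
Since $h^aG\delta_i=[h,G]\delta_i+(h_i-h_a)G\delta_i$, and likewise for $G^*$, we find from \eqref{energy} that
\begin{equation}\label{Ne}
\nu\bigl[|\Delta|^2\cN_e(h)^2\bigr]\le C\|[G,h]\|_\HS^2+C\lambda^{-1}\ip h{\wt Dh}\le C .
\end{equation}

\begin{lemma}\label{lem:first}
If $V$ is Hermitian and $|V_{ab}|\le C\eps(\delta_{ab}+\wt S_{ab})$, then $\ip g{(\partial_VB)h}\approx0$.
\end{lemma}

\begin{proof}
We have $\partial_VU=-2\ii\eta_sGVG^*U$. Since $g$ and $h$ commute, \eqref{BU} gives
\[
\ip g{(\partial_VB)h}=\frac{\ii}{2\eta_s}\tr\bigl([g,GVG^*](\wt h-h)\bigr).
\]
Here $\|\wt h-h\|_\HS=2\eta_s\|[G,h]\|_\HS\le4\eta_s$. It remains to show that $\|[g,GVG^*]\|_\HS\le C\eps/\lambda$. The two terms in which the commutator falls on a resolvent obey this bound, because $\|V\|\le C\eps$. For the third, set $P:=[g,V]$, $I:=\im G$ and $v_a:=\sum_b|P_{ab}|=\sum_b|P_{ba}|$. Then
\[
\eta_s^2\|GPG^*\|_\HS^2=\tr(PIP^*I)\le\frac12\sum_{a,b,i,j}|P_{ab}||P_{ij}|\bigl(|I_{bj}|^2+|I_{ia}|^2\bigr)=\sum_{a,i}v_a|I_{ai}|^2v_i\le\frac C\lambda\|v\|^2 .
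\]
The last step uses $\sum_i|I_{ai}|^2\le\pi_a$. Finally, $\|v\|^2\le C\eps^2\ip g{\wt Dg}\le C\eps^2\lambda$.
\end{proof}

\subsection{The drift}

\begin{lemma}\label{lem:drift}
We have $\cA B=\lambda^{-2}-(\lambda^{-1}-B)S(\lambda^{-1}-B)+\mathcal R$, where $\|w^{-1}\mathcal Rw^{-1}\|\le C\eps/\lambda$.
\end{lemma}

\begin{proof}
\emph{Step 1: a single jump.} By \eqref{Gamma}, $U'=(1-2\ii\eta_sG\Gamma G^*)U$. The first factor is unitary and within $C|\Delta|$ of the identity. Expanding its logarithm and using the Ward identity, we get $U'=\ee^{\ii Q}U$ with
\[
Q=-2\eta_sG\wh\Delta G^*,\qquad
\wh\Delta:=\sum_{j\ge1}\frac1j\,\Gamma\bigl(2\ii(\im G)\Gamma\bigr)^{j-1}=\Delta-\Delta(\re G)\Delta+O(|\Delta|^3).
\]
The matrix $Q$ is Hermitian and $\|Q\|\le C|\Delta|$. Hence $\wh\Delta$ is Hermitian, and it is supported on $e\times e$.

The function $r\mapsto\tr(g\ee^{\ii rQ}\wt h\ee^{-\ii rQ})$ has second derivative $\tr([Q,g]\ee^{\ii rQ}[Q,\wt h]\ee^{-\ii rQ})$. For any $P$ supported on $e\times e$, replacing $g,h$ by $g^a,h^a$ in the commutators shows that
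\begin{align*}
\|[GPG^*,g]\|_\HS&\le C\lambda^{-1/2}\|P\|\,\cN_e(g),\\
\|[GPG^*,\wt h]\|_\HS=\|[G^*PG,h]\|_\HS&\le C\lambda^{-1/2}\|P\|\,\cN_e(h).
\end{align*}
Taylor's formula, together with $\wh\Delta-\Delta=O(|\Delta|^2)$, therefore yields
\[
\ip g{(B'-B)h}=\ip g{(\partial_{\wh\Delta}B)h}-\mathcal I+O\bigl(\lambda^{-1}|\Delta|^3\cN_e(g)\cN_e(h)\bigr),
\]
where
\[
\mathcal I:=\tfrac12\tr\bigl([G\Delta G^*,g][G\Delta G^*,\wt h]\bigr).
\]
By \eqref{Ne}, the $\nu$-integral of the error term is $O(\eps/\lambda)$.

\emph{Step 2: the first-order terms.} Let $\partial_\eta$ denote the derivative with respect to the imaginary part of the spectral parameter. Since $\partial_sz_s=-\omega$, Step 1 gives
\[
\ip g{(\cA B)h}\approx\ip g{(\partial_VB)h}-\lambda^{-1}\eta_s\ip g{(\partial_\eta B)h}-\nu[\mathcal I],\qquad V:=\re\omega+\nu[\wh\Delta-\Delta].
\]
We have $V_{aa}=\re\omega-\sum_b\wt S_{ab}\re G_{bb}+O(\eps)=O(\eps)$. For $a\ne b$ we have $(\Delta(\re G)\Delta)_{ab}=\Delta_{ab}^2(\re G)_{ba}$, so $|V_{ab}|\le C\eps\wt S_{ab}$. By Lemma \ref{lem:first},
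\begin{equation}\label{step2}
\ip g{(\cA B)h}\approx-\lambda^{-1}\eta_s\ip g{(\partial_\eta B)h}-\nu[\mathcal I].
\end{equation}

\emph{Step 3: the second-order term.} Let $e=\{a,b\}$. Replace $g,h$ by $g^a,h^a$ in $\mathcal I$ and expand. This gives
\[
\mathcal I=\tr(\Delta P^1\Delta P^2)-\re\tr(\Delta G^*G\Delta P^3),
\]
with $P^1:=G^*g^aG$, $P^2:=Gh^aG^*$ and $P^3:=G^*g^aUh^aG^*$. For $a\ne b$ and any matrices $P,R$,
\begin{equation}\label{fourterms}
\tr(\Delta P\Delta R)=|\Delta|^2(P_{bb}R_{aa}+P_{aa}R_{bb})+\Delta_{ab}^2P_{ba}R_{ba}+\Delta_{ba}^2P_{ab}R_{ab}.
\end{equation}
The last two terms of \eqref{fourterms} contribute to $\mathcal I$ at most
\[
C|\Delta|^2\bigl(|P^1_{ba}||P^2_{ba}|+\eps\lambda^{-1}\cN_e(g)\cN_e(h)\bigr),
\]
because $|(G^*G)_{ab}|\le\eps/\eta_s$. By \eqref{block} with $\phi=\wt S\delta_a$,
\[
\sum_{a,b}\wt S_{ab}|(Gh^aG^*)_{ba}|^2\le\frac{C\eps}\lambda\sum_a\|[h,G^*]\delta_a\|^2\le\frac{C\eps}\lambda ,
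\]
and the same holds for $G^*g^aG$. Together with \eqref{Ne}, this shows that these terms contribute $O(\eps/\lambda)$ to $\nu[\mathcal I]$.

For the remaining terms set $p:=-B^*g$, $q:=-Bh$ and $r_i:=\re(G^*g^iUh^iG^*)_{ii}$. Abbreviate $\nabla g:=g_b-g_a$ and $\nabla h:=h_b-h_a$. Since $g^a=g^b+\nabla g$ and $h^a=h^b+\nabla h$, we have
\begin{gather*}
P^1_{aa}=p_a,\qquad P^1_{bb}=p_b+\pi_b\nabla g,\qquad P^2_{aa}=q_a,\qquad P^2_{bb}=q_b+\pi_b\nabla h,\\
\re P^3_{aa}=r_a,\qquad \re P^3_{bb}=r_b+q_b\nabla g+p_b\nabla h+\pi_b\nabla g\nabla h .
\end{gather*}
An edge with $a=b$ gives $\mathcal I=|\Delta|^2(p_aq_a-\pi_ar_a)$. Writing the sum over edges as a sum over ordered pairs, we obtain
\[
\nu[\mathcal I]\approx\sum_{a,b}\wt S_{ab}\Bigl(p_bq_a+\pi_bq_a\nabla g+\pi_bp_a\nabla h-\pi_br_a-\tfrac12\pi_a\pi_b\nabla g\nabla h\Bigr).
\]
By \eqref{energy} we have $\|p\|+\|q\|\le C\lambda^{-1/2}$, $\|r\|_1\le\|[G,g]\|_\HS\|[G,h]\|_\HS\le4$, and $\sum\wt S_{ab}((\nabla g)^2+(\nabla h)^2)\le C\lambda$. We may therefore replace each $\pi_i$ by $\lambda^{-1}$, which gives
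\[
\nu[\mathcal I]\approx\ip p{\wt Sq}-\lambda^{-1}\ip{\wt Dg}q-\lambda^{-1}\ip p{\wt Dh}-\lambda^{-2}\ip g{\wt Dh}-\lambda^{-1}\sum_ar_a .
\]
Regularity and \eqref{energy} imply $\|(\wt D-D)g\|+\|(\wt D-D)h\|\le C\eps\lambda^{1/2}$ and $|\ip g{(\wt D-D)h}|\le C\eps\lambda$. Since also $\|\wt S-S\|\le C\eps$, we may drop the tildes:
\begin{equation}\label{step3}
\nu[\mathcal I]\approx\bigl\langle g,\bigl(BSB+\lambda^{-1}(DB+BD)-\lambda^{-2}D\bigr)h\bigr\rangle-\lambda^{-1}\sum_ar_a .
\end{equation}

\emph{Step 4: an exact cancellation.} We claim that
\begin{equation}\label{step4}
\sum_ar_a=(2+\eta_s\partial_\eta)\ip g{Bh}.
\end{equation}
Set $t_1:=\tr(ghGG^*)$ and $t_2:=\tr(gGhG^*)$, so that $\ip g{Bh}=t_1-t_2$. Expanding the commutators gives
\[
\sum_ar_a=\re\tr\bigl([G^*,g]U[h,G^*]\bigr)=\re\tr(ghG^{*2})+\re\bigl(2\ii\eta_s\tr(gGhG^{*2})\bigr)-2t_2+t_1 .
\]
Now $\partial_\eta G=\ii G^2$ and $\partial_\eta(\eta_sGG^*)=\re G^2$. The first term on the right is thus $(1+\eta_s\partial_\eta)t_1$, and the second is $-\eta_s\partial_\eta t_2$. This proves \eqref{step4}.

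Insert \eqref{step3} and \eqref{step4} into \eqref{step2}. The derivatives $\partial_\eta B$ cancel, and since $D=1-S$ we are left with
\[
\ip g{(\cA B)h}\approx\bigl\langle g,\bigl(\lambda^{-1}(SB+BS)-BSB+\lambda^{-2}(1-S)\bigr)h\bigr\rangle .\qedhere
\]
\end{proof}

\subsection{The jumps}

\begin{lemma}\label{lem:jumps}
The function $\Phi=Z$ satisfies the hypotheses of Lemma \ref{lem:mart} with $R=C\eps$.
\end{lemma}

\begin{proof}
Let $u:=(B'-B)h$. By transposition, it suffices to show that $\|w^{-1}u\|\le C\eps$ and $\nu[\|w^{-1}u\|^2]\le C\eps^2/\lambda$.

Both $B$ and $B'$ annihilate constants. So if $k$ differs from $h$ by a constant, \eqref{BU} and $U'=U-2\ii\eta_sG\Gamma G$ give
\[
u_x=-\eta_s^{-1}\im(G\Gamma P)_{xx}-(G\Gamma GkG^*\Gamma^*G^*)_{xx},\qquad P:=GkU^* .
\]
Let $\theta:=\max_{j\in e}\|kG^*\delta_j\|$. For $i,j\in e$, row $j$ of $P$ has norm at most $\theta$, and $|(GkG^*)_{ij}|\le C\lambda^{-1/2}\theta$. Using \eqref{apriori} we find
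\[
\|u\|_1\le C\lambda^{-3/2}|\Delta|\theta,\qquad
\|u\|\le\frac C\lambda\Bigl(\eps|\Delta|\theta+\sum_{i,j\in e}|\Gamma_{ij}P_{ji}|\Bigr).
\]
By \eqref{dual},
\begin{equation}\label{jumpbound}
\|w^{-1}u\|^2\le\frac C\lambda\Bigl(\eps^2|\Delta|^2\theta^2+\sum_{i,j\in e}|\Gamma_{ij}P_{ji}|^2\Bigr).
\end{equation}

First take $k=h$. For a unit vector $v$, the vector $(|G_{jx}|v_x)_x$ has Euclidean norm $O(1)$ and $\ell^1$-norm $O(\lambda^{-1/2})$. By \eqref{dual}, its scalar product with $h$ is $O(\lambda^{1/2})$. Taking the supremum over $v$ gives $\theta\le C\lambda^{1/2}$. Hence \eqref{jumpbound} yields $\|w^{-1}u\|\le C|\Delta|\le C\eps$.

Next take $k=h^a$, where $e=\{a,b\}$. Then $\theta\le\cN_e(h)$, so the first term of \eqref{jumpbound} is handled by \eqref{Ne}. For the second, write $P_{ji}=([G,h]U^*)_{ji}+(h_j-h_a)\overline{G_{ij}}$. The last summand vanishes if $a=b$. If $a\ne b$, then $|\Gamma_{ij}G_{ij}|\le C\eps|\Delta|$ for all $i,j\in e$. Therefore
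\[
\nu\Bigl[\sum_{i,j\in e}|\Gamma_{ij}P_{ji}|^2\Bigr]\le2\|\wh S\|_{\max}\|[G,h]\|_\HS^2+C\eps^2\ip h{\wt Dh}\le C\eps^2 .\qedhere
\]
\end{proof}

\subsection{Conclusion of the estimate}

\begin{proof}[Proof of Proposition \ref{prop:Z}]
We have $\partial_s\bar B=\lambda^{-2}-\Theta_sS\Theta_s$ and $\partial_sw=\frac12(\lambda^{-1}+S\Theta_s)w$. Lemma \ref{lem:drift} therefore gives
\[
\cA Z=-\Xi Z-Z\Xi-ZwSwZ+O(\eps/\lambda),\qquad \Xi:=\tfrac12(\lambda^{-1}-S\Theta_s),
\]
with the error in operator norm. The quadratic term is at most $2K^6\eps^2/\lambda\le\eps/\lambda$. The matrices $\Xi_s$ commute and satisfy $0\le\Xi_s\le1/\lambda$.

Let $\cM$ be the martingale part of $Z$. By Lemmas \ref{lem:mart} and \ref{lem:jumps}, $\sup_{s\le\sigma}\|\cM_s\|\le CK\eps$ with the stated probability. The function $Z-\cM$ is absolutely continuous, and on this event
\[
\partial_s(Z-\cM)=-\Xi(Z-\cM)-(Z-\cM)\Xi+O(K\eps/\lambda).
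\]
The propagators $\exp(-\int\Xi)$ are contractions. The claim follows from Duhamel's formula, \eqref{basic} and \eqref{initial}.
\end{proof}

\section{The resolvent entries}\label{sec:entries}

It remains to improve the second bound of \eqref{stop}. By regularity, this amounts to estimating $SFS$.

\begin{proposition}\label{prop:SFS}
With probability at least $1-Cn^2\ee^{-2K}$ we have $\sup_{s\le\sigma}\|SFS\|_{\max}\le CK^6\Psi^2$.
\end{proposition}

\subsection{Evolution of a column of $FS$}

Fix $y\in\Lambda$ and let $s<\sigma$. Set $\phi:=S\delta_y$, $Y:=G\phi G^*\ge0$ and $u_x:=Y_{xx}=(FS)_{xy}$. By \eqref{apriori} and \eqref{block},
\begin{equation}\label{ubounds}
\|Y\|_{\max}=\|u\|_\infty\le C\eps^2,\qquad \|u\|_1\le C/\lambda,\qquad \|Y\delta_x\|^2\le C\eps u_x/\lambda .
\end{equation}

\begin{lemma}\label{lem:u}
Let $v_x:=\nu[(u'_x-u_x)^2]$. Then
\[
\cA u_x\le CK^2(FSu)_x+\frac{C\eps^{5/2}}\lambda,\qquad |u_x'-u_x|\le C\eps^3,\qquad v_x\le\frac{C\eps^5}\lambda,\qquad \|v\|_1\le\frac{C\eps^3}{\lambda^2}.
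\]
\end{lemma}

\begin{proof}
By \eqref{Gamma}, $\cA G=GVG$ with $V:=\nu[\Delta-\Gamma]-\omega$. As in Step 2 of the proof of Lemma \ref{lem:drift}, $|V_{ab}|\le C\eps(\delta_{ab}+\wt S_{ab})$, so $\|V\|\le C\eps$. With $\vartheta_x:=(G\Gamma Y\Gamma^*G^*)_{xx}$ we have
\[
u_x'-u_x=-2\re(G\Gamma Y)_{xx}+\vartheta_x,\qquad \cA u_x=2\re(GVY)_{xx}+\nu[\vartheta_x].
\]
The Cauchy--Schwarz inequality gives $0\le\vartheta_x\le4\sum_{i,j}F_{xi}|\Gamma_{ij}|^2u_j\le C\eps^4$. Together with $|(G\Gamma Y)_{xx}|\le C\eps^3$, this bounds the jumps. It also gives $\nu[\vartheta_x]\le4(F\wh Su)_x$. Hence, by \eqref{Shat},
\[
\nu[\vartheta_x]\le CK^2(FSu)_x+C\eps^4/\lambda,\qquad \nu[\vartheta_x]\le C\eps^2/\lambda,\qquad \sum_x\nu[\vartheta_x]\le C/\lambda^2 .
\]
Moreover $|(GVY)_{xx}|\le C\lambda^{-1/2}\eps\|Y\delta_x\|\le C\eps^{5/2}/\lambda$, which proves the first claim. Finally,
\[
\nu\bigl[|(G\Gamma Y)_{xx}|^2\bigr]\le4\sum_j(F\wh S)_{xj}|Y_{jx}|^2\le C\eps^2\|Y\delta_x\|^2\le C\eps^3u_x/\lambda .
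\]
Thus $v_x\le C\eps^3u_x/\lambda+C\eps^4\nu[\vartheta_x]$, and the last two claims follow.
\end{proof}

\subsection{Proof of Proposition \ref{prop:SFS}}

We first bound $\Phi:=\lambda\|u\|^2$. By \eqref{basic}, \eqref{FTheta}, \eqref{ubounds} and \eqref{eps},
\[
\ip u{FSu}\le\Psi^2\|u\|_1^2+\|F-\Theta_s\|\,\|u\|_\infty\|u\|_1\le\frac{C(\Psi^2+K^3\eps^3)}{\lambda^2}\le\frac{C\Psi^2}{\lambda^2}.
\]
This is the step that uses the bound on $Z$. Lemma \ref{lem:u} and $u\ge0$ now give
\[
\cA\Phi\le2\lambda\ip u{\cA u}+\lambda\|v\|_1\le CK^2\Psi^2/\lambda .
\]
A jump of $\Phi$ equals $X_1+X_2$, where $X_1:=2\lambda\ip u{u'-u}$ and $X_2:=\lambda\|u'-u\|^2$. The entries of $G'$ are bounded, so $\|u'\|_1\le C/\lambda$. Hence $|X_1|+X_2\le C\eps^3$. Furthermore,
\[
\nu[X_1^2]\le4\lambda^2\|u\|_1\ip uv\le C\eps^5/\lambda,\qquad \nu[X_2^2]\le C\eps^3\lambda\|v\|_1\le C\eps^6/\lambda .
\]
Lemma \ref{lem:mart} applies with $R=C\eps^{5/2}\le C\Psi^2$. By \eqref{initial}, $\Phi_{s_0}\le C\Psi^2$. We use \eqref{dynkin}, take a union bound over $y$, and repeat the argument for the transpose. With probability at least $1-4n\ee^{-2K}$ we obtain
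\begin{equation}\label{l2}
\|FS\delta_y\|^2+\|F^*S\delta_y\|^2\le CK^3\Psi^2/\lambda\qquad\text{for all $y$ and all $s\le\sigma$}.
\end{equation}

Next consider $(SFS)_{xy}=\ip{S\delta_x}u$, which is initially $O(\Psi^2)$. It is a convex combination of the components of $u$, so Lemma \ref{lem:mart} again applies with $R=C\eps^{5/2}$. On the event \eqref{l2},
\[
\cA(SFS)_{xy}\le CK^2\ip{F^*S\delta_x}{Su}+C\eps^{5/2}/\lambda\le CK^5\Psi^2/\lambda .
\]
Integration and a union bound over $x,y$ complete the proof. \qed

\subsection{Proof of Theorem \ref{thm:local}}

The events of \eqref{allregular} and of Propositions \ref{prop:Z} and \ref{prop:SFS} hold together with probability at least $1-\ee^{-K}$. We work on their intersection. By \eqref{initial}, $\sigma>s_0$. By \eqref{Gamma}, a jump changes each entry of $G$ by $O(K\Psi)$, so $\|G_\sigma-\omega\|_{\max}\le2\eps$. Regularity and the two propositions then give
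\[
\|G_\sigma-\omega\|_{\max}\le CK^7\Psi\le\eps/2,\qquad \|Z_\sigma\|\le CK^2\eps\le K^3\eps/2 .
\]
The process is right-continuous, so $\sigma=s_1$. The conditions \eqref{stop} thus hold at $s_1$, and \eqref{FTheta} gives $\|F_{s_1}-\Theta_{s_1}\|\le CK^{10}\Psi/\eta$. Since $\sqrt{s_1}\,G_{s_1}$ has the law of $G(z)$ and $\sqrt{s_1}\,\omega=m$, we obtain \eqref{local}. Lemma \ref{lem:A} concludes the proof. \qed

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:deloc}}\label{sec:time}

From now on $S$ is given by \eqref{band}. For $p\in(2\pi/N)\Z^d$, the plane wave $\ee^{\ii p\cdot x}$ is an eigenvector of $S$ with eigenvalue
\[
\mathsf s(p):=\frac1M\sum_{x\in\Lambda_N}f(x/W)\cos(p\cdot x).
\]

\begin{lemma}\label{lem:walk}
If $W$ and $N/W$ are large enough, then the spectrum of $S$ lies in $[-1+c,1]$, and for $0<\eta\le1$
\[
\Psi^2\le\frac C{N^d\eta}+C\begin{cases}W^{-1}\eta^{-1/2}&\text{if }d=1,\\ W^{-2}\log(2/\eta)&\text{if }d=2,\\ W^{-d}&\text{if }d\ge3.\end{cases}
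\]
In the setting of Theorem \ref{thm:main}, if $\ell p\to\xi$ then $\tau(1-\mathsf s(p))\to\frac12\xi\cdot\Sigma\xi$.
\end{lemma}

\begin{proof}
See Appendix \ref{app:walk}.
\end{proof}

\subsection{The Laplace transform in time}

By Lemma \ref{lem:N} we assume $N\le N_0^2$. Choose $p=p(W)\in(2\pi/N)\Z^d$ with $\ell p\to\xi\in\R^d$. Set $a:=\frac12\xi\cdot\Sigma\xi$ and $\mu_E:=\sqrt{1-E^2/4}$, and define
\[
\chi_y(T):=\sum_x\varrho_y(\tau T,x)\ee^{\ii p\cdot x},\qquad
\wh L(T):=\int\ee^{\ii\xi\cdot X}L_T(\dd X)=\frac1\pi\int_{-2}^2\dd E\,\mu_E\,\ee^{-\mu_EaT}.
\]
The last equality is the substitution $\mu=\mu_E$. For a random vector $v$ let $\|v\|_*^2:=n^{-1}\sum_y\E|v_y|^2$. We identify scalars with constant vectors.

\begin{lemma}\label{lem:laplace}
For each $\zeta>0$ we have $\bigl\|\int_0^\infty\dd T\,\zeta\ee^{-\zeta T}(\chi(T)-\wh L(T))\bigr\|_*\to0$.
\end{lemma}

\begin{proof}
Let $\eta:=\zeta/\tau$. Plancherel's theorem in the time variable gives
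\begin{equation}\label{plancherel}
\int_0^\infty\dd T\,\zeta\ee^{-\zeta T}\chi_y(T)=\frac1\pi\int_\R\dd E\,v^p_y(E),\qquad v^p_y(E):=\eta\sum_xF_{xy}(E+\ii\eta)\,\ee^{\ii p\cdot(x-y)}.
\end{equation}
Fix a small $\gamma>0$ and set $K:=(\log(W\tau))^{2/\alpha}$. Since $N\ge\ell$ for large $W$, Lemma \ref{lem:walk} gives $\Psi^2\le C\sqrt\tau/W$ if $d=1$, and $\Psi^2\le CW^{-2}\log\tau$ if $d\ge2$. By \eqref{times}, both conditions \eqref{Kcond} hold for large $W$.

Apply the transpose of the second bound in \eqref{local} to the plane wave. On the exceptional event use $|v_y^p|\le1/\eta$. Uniformly for $|E|\le2-\gamma$ we get
\[
\Bigl\|v^p(E)-\frac{\eta}{\eta/\im m+1-\mathsf s(p)}\Bigr\|_*\le K^{11}\Psi+C\eta^{-1}\ee^{-K^\alpha/8}\longrightarrow0 .
\]
By Lemma \ref{lem:walk} the fraction converges uniformly to $\mu_E\zeta/(\zeta+\mu_Ea)$, which equals $\int_0^\infty\dd T\,\zeta\ee^{-\zeta T}\mu_E\ee^{-\mu_EaT}$.

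For the remaining energies we use $|v^p_y|\le v^0_y$. For $p=0$ both sides of \eqref{plancherel} equal one. The case $p=0$ of the convergence just proved therefore yields
\[
\limsup_{W\to\infty}\Bigl\|\frac1\pi\int_{|E|>2-\gamma}\dd E\,v^p(E)\Bigr\|_*\le1-\frac1\pi\int_{|E|\le2-\gamma}\dd E\,\mu_E .
\]
The right-hand side tends to zero with $\gamma$.
\end{proof}

\subsection{Fixed times}

\begin{lemma}\label{lem:fixed}
We have $\sup_{0\le T\le T_0}\|\chi(T)-\wh L(T)\|_*\to0$.
\end{lemma}

\begin{proof}
We first show that $\chi$ is asymptotically equicontinuous. Let $P$ be multiplication by $\ee^{\ii p\cdot x}$, and let $P(T):=\ee^{\ii\tau TH/2}P\ee^{-\ii\tau TH/2}$. Then $\chi_y(T)=(P^*P(T))_{yy}$. With $k(T):=n^{-1}\E\tr P^*P(T)$ we get
\[
\|\chi(T)-\chi(T')\|_*^2\le n^{-1}\E\|P(T)-P(T')\|_\HS^2=2-2\re k(T-T').
\]
Expanding in an eigenbasis of $H$ shows that $k$ is the characteristic function of a probability measure on $\R$. For $|T|\le1/\zeta$ and real $x$ we have $1-\cos(xT)\le4x^2/(\zeta^2+x^2)$. Integrating against that measure gives
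\[
1-\re k(T)\le4\Bigl(1-\re\int_0^\infty\dd T'\,\zeta\ee^{-\zeta T'}k(T')\Bigr)\le\frac{4a}\zeta+o(1),
\]
where the last step is Lemma \ref{lem:laplace}. On any interval of length $1/\zeta$, the function $\chi$ thus varies by at most $(8a/\zeta)^{1/2}+o(1)$ in the norm $\|\cdot\|_*$. The function $\wh L$ varies by at most $a/\zeta$.

The functions $\ee^{-\zeta T}$, $\zeta>0$, span a dense subspace of $L^1(0,\infty)$, and $\|\chi-\wh L\|_*\le2$. By Lemma \ref{lem:laplace}, the average of $\chi-\wh L$ over any fixed interval therefore tends to zero. Cover $[0,T_0]$ by finitely many intervals of length $1/\zeta$, let $W\to\infty$, and then let $\zeta\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\varphi\in C_c^\infty(\R^d)$ and $\wh\varphi(\xi):=\int\dd X\,\ee^{-\ii\xi\cdot X}\varphi(X)$. For large $W$, Poisson summation gives
\[
\varphi(x/\ell)=(\ell/N)^d\sum_{p\in(2\pi/N)\Z^d}\wh\varphi(\ell p)\,\ee^{\ii p\cdot x},\qquad x\in\Lambda_N .
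\]
Insert this into \eqref{main}. The terms with $|\ell p|>R$ are uniformly small for large $R$, since $\wh\varphi$ decays rapidly. Lemma \ref{lem:fixed} holds along every sequence for which $\ell p$ converges, and hence uniformly for $|\ell p|\le R$. What remains is a Riemann sum of mesh $2\pi\ell/N\to0$. As $W\to\infty$ and then $R\to\infty$, it converges to $\int\varphi\,\dd L_T$, uniformly for $T\le T_0$.
\end{proof}

\subsection{Delocalization}

\begin{proof}[Proof of Corollary \ref{cor:deloc}]
We may assume that $\gamma$ is small. Set $K:=(\log N)^{2/\alpha}$ and $\eta:=K^{161}(N^{-d}+\mathbf 1(d=1)W^{-2})$. If $C$ is large, then $\eta\le1$, and \eqref{Kcond} holds by Lemma \ref{lem:walk}. Apply Theorem \ref{thm:local} at $O(1/\eta)$ energies that are $\eta$-dense in $[-2+\gamma,2-\gamma]$. With probability at least $1-N^{-k}$, we have $\im G_{xx}(E+\ii\eta)\le2$ for all these $E$ and all $x$. If the eigenvalue of $\psi$ is within $\eta$ of $E$, then $|\psi(x)|^2\le2\eta\im G_{xx}(E+\ii\eta)\le4\eta$.
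\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:regular}}\label{app:regular}

\subsection{Condition (i)}

For $e=\{a,b\}$ let $v_e:=J(\delta_a-\delta_b)$. The entries of $J^2=1+s_1S\Theta_{s_1}$ are nonnegative, so \eqref{basic} gives $\|v_e\|^2\le2(1+\Psi^2)\le4$. We have
\[
J(\wt D-D)J=\sum_e(\wt S_{ab}-S_{ab})\,v_ev_e^* .
\]
The summands are independent and centred, with norms at most $4K^2\Psi^2$. Since $\E(\wt S_{ab}-S_{ab})^2\le K^2\Psi^2S_{ab}$, their variances add up to at most $4K^2\Psi^2JDJ\le8K^2\Psi^2$. By \eqref{freedman}, the norm of the sum exceeds $K^2\Psi$ with probability at most $2n\ee^{-cK^2}$. The scalar case of \eqref{freedman} bounds the row sums of $\wt S-S$ in the same way.

\subsection{Condition (ii)}

Fix $s$. Let $G^{(xy)}$ be the resolvent at $z_s$ of $\sqrt sH$ with the rows and columns $x,y$ removed, and let $G^{(x)}:=G^{(xx)}$. For $a,b\notin\{x,y\}$ set $P_{ab}:=\sqrt{S_{xa}}\,G^{(xy)}_{ab}\sqrt{S_{by}}$. We claim that with probability at least $1-Cn\ee^{-4K}$
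\begin{equation}\label{lde}
\Bigl|\sum_{a,b}A_{xa}P_{ab}A_{by}-\delta_{xy}\tr P\Bigr|\le CK^3\|P\|_\HS .
\end{equation}
Condition on $P$ and order $\Lambda$. Hoeffding's inequality gives $|\sum_{a<b}A_{xa}P_{ab}|\le CK^{3/2}\|P\delta_b\|$ for all $b$, with this probability. The terms with $a<b$ form a martingale indexed by $b$. Azuma's inequality, applied after discarding the increments for which the preceding bound fails, bounds their sum by $CK^3\|P\|_\HS$. The terms with $a>b$ are symmetric, and those with $a=b$ are handled by Hoeffding's inequality. This proves \eqref{lde}.

Both sides of \eqref{lde} are Lipschitz in $\sqrt s$ with constant $(Kn/\eta)^C$, and $\Psi\ge n^{-1/2}$. Take a union bound over $x,y$ and over a net of values of $\sqrt s$. With probability at least $1-\ee^{-3K}$, the bound \eqref{lde} then holds for all $s,x,y$, with an additional error $\Psi$.

Suppose now that $\|G-\omega\|_{\max}\le2\eps$. The identity $G^{(x)}_{ab}=G_{ab}-G_{ax}G_{xb}/G_{xx}$, applied at most twice, gives $G^{(xy)}_{ab}=G_{ab}+O(\eps^2)$. By \eqref{eps}, the error in \eqref{lde} is therefore $O(\Upsilon)$, where $\Upsilon:=K^3(\Psi+\|SFS\|_{\max}^{1/2})$. Let $v_x:=G_{xx}-\omega$. Schur's complement formula yields
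\begin{align*}
G_{xy}&=-G_{xx}G^{(x)}_{yy}\Bigl(\sqrt sH_{xy}-s\sum_{a,b}H_{xa}G^{(xy)}_{ab}H_{by}\Bigr)=O(\Upsilon)\qquad(x\ne y),\\
\frac1{G_{xx}}&=\sqrt sH_{xx}-z_s-s\sum_{a,b}H_{xa}G^{(x)}_{ab}H_{bx}=\frac1\omega-s(Sv)_x+O(\Upsilon).
\end{align*}
Since $1/G_{xx}=1/\omega-v_x/\omega^2+O(\eps^2)$, we get $\|(1-s\omega^2S)v\|_\infty\le C\Upsilon$.

The matrix $R:=(1+s\omega^2S)/2$ is a contraction on $\ell^\infty$. By the assumption on the spectrum of $S$, we also have $\|R\|\le\max(1-\gamma/2,|\re\omega|)\le1-c$. The $\ell^\infty$ operator norm of $(1-s\omega^2S)^{-1}=\frac12\sum_{j\ge0}R^j$ is thus at most
\[
\sum_{j\ge0}\min\bigl(1,\sqrt n(1-c)^j\bigr)\le C\log(2n)\le CK.
\]
Hence $\|v\|_\infty\le CK\Upsilon$, which proves (ii). \qed

\section{Proof of Lemma \ref{lem:walk}}\label{app:walk}

By \eqref{fdecay}, $f$ is bounded and $M\le CW^d$. Moreover $f$ is positive at some point of continuity, so $f\ge c$ on a cube. Hence $M\ge cW^d$, and the measure $f(x/W)/M$ on $\Lambda_N$ dominates a constant multiple of the uniform distribution on a lattice cube of side comparable to $W$. The Fourier transform of that distribution is a product of normalized Dirichlet kernels. It follows that
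\[
1-|\mathsf s(p)|\ge c\min(1,W^2|p|^2),\qquad p\in[-\pi,\pi]^d .
\]
By \eqref{fdecay} we also have $\mathsf s(p)\ge1-CW^2|p|^2$. Together these bounds give $\mathsf s(p)\ge-1+c$.

The series in \eqref{Psi} equals $S+S^2(\eta+1-S)^{-1}$. Summing over the dual torus, we get
\[
\Psi^2\le CW^{-d}+\frac1{N^d}\sum_p\frac{\mathsf s(p)^2}{\eta+1-\mathsf s(p)} .
\]
The term $p=0$ gives $1/(N^d\eta)$. By Parseval's identity, the terms with $W|p|\ge1$ give at most $C\sum_xS_{0x}^2\le CW^{-d}$. The other terms give at most $C\int_{|p|\le C/W}\dd p\,(\eta+W^2|p|^2)^{-1}$, which has the stated size.

Finally, write $p\cdot x=\tau^{-1/2}(\ell p)\cdot(x/W)$. Then $\tau(1-\mathsf s(p))$ is $W^d/M$ times a Riemann sum whose integrand converges almost everywhere to $\frac12f(X)(\xi\cdot X)^2$. Dominated convergence applies by \eqref{fdecay}, and it also gives $M/W^d\to1$. This proves the last claim. \qed

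\end{document}
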